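\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=30mm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\GamL}{\Gamma L}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Soc}{Soc}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title{Overgroups of primitive groups: polynomial bounds and algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{primitive permutation group, overgroup, normalizer, $2$-closure, irreducible linear group}
\subjclass[2020]{20B15, 20B35, 20B40, 68Q25}

\begin{abstract}
We prove that a primitive permutation group $G$ of degree $n$ has at most $n^c$ minimal overgroups in the symmetric group, where $c$ is an absolute constant, and that all of them can be found in deterministic polynomial time. Conjugacy of primitive groups can also be decided in polynomial time. As a corollary we obtain polynomial-time algorithms for the normalizer and the $2$-closure of a primitive group, and for the automorphism and isomorphism problems for graphs, hypergraphs and codes that are given with a primitive group of automorphisms.
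\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a permutation group on a finite set $\Omega$ of size $n$. An \emph{overgroup} of $G$ is a subgroup $K$ of $\Sym(\Omega)$ containing $G$, and it is \emph{minimal} if $G$ is a maximal subgroup of $K$. For groups $H\le\Gamma$, we call $L\subseteq\Gamma$ a \emph{test set} for $H$ in $\Gamma$ if every subgroup $K$ with $H<K\le\Gamma$ contains an element of $L\setminus H$. A base for $G$ is a set of points that detects every non-identity element of $G$; a test set detects every proper overgroup.

One of the main reasons for studying bases of primitive groups is computation. The explicit form of Pyber's conjecture proved by Halasi, Liebeck and Mar\'oti \cite{HLM} gives a base of size at most $2\log|G|/\log n+24$. (Logarithms are to base $2$.) This essentially determines the cost of a search through base images, but that cost is not polynomial in $n$, even for $PGL_d(2)$. Moreover, a base for $G$ need not be a base for an overgroup, and two basic problems ask precisely for an overgroup.

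The first is to compute the normalizer of $G$ in $\Sym(\Omega)$; see Luks \cite{Luks93}. A polynomial-time algorithm is known for simple groups \cite{LM}, and for primitive groups of certain types \cite{Siccha}. For arbitrary primitive groups, Roney-Dougal and Siccha \cite{RDS} used small bases to obtain a quasipolynomial algorithm, which was extended in \cite{CRD}.

The second is to compute the \emph{$k$-closure} of $G$, the largest group having the same orbits as $G$ on $\Omega^k$. For $k=2$ this can be done in quasipolynomial time by a graph isomorphism algorithm \cite{Babai,HJ}. Polynomial-time algorithms have been found for special classes, among them groups of odd order \cite{EP}, supersolvable groups \cite{PV} and rank $3$ groups \cite{Skr}.

The types of overgroup that a primitive group can have were determined in \cite{LPS87,Praeger}; see also \cite{Asch09}. We show that minimal overgroups are few, and easy to find.

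\begin{thm}\label{main}
There is a deterministic polynomial-time algorithm which, given generators for a primitive permutation group $G$ of degree $n$, finds a test set for $G$ in $\Sym(n)$. In particular, $G$ has at most $n^c$ minimal overgroups, where $c$ is an absolute constant, and they can be listed in polynomial time.
\end{thm}

Primitivity cannot be weakened to transitivity. If $V$ is regular and elementary abelian of order $n=2^d$, then the involutions in $GL_d(2)$ give $n^{(1/2+o(1))\log n}$ minimal overgroups of $V$.

The same methods solve the conjugacy problem.

\begin{thm}\label{conj}
Given two primitive subgroups of $\Sym(n)$, one can decide in deterministic polynomial time whether they are conjugate, and find a conjugating element if they are.
\end{thm}

\begin{cor}\label{cor}
Given a primitive group $G\le\Sym(n)$, the following can be computed in deterministic polynomial time:
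\begin{itemize}
\item[(i)] any overgroup of $G$ for which a polynomial-time membership test is given;
\item[(ii)] the normalizer of $G$ in $\Sym(n)$, and the $k$-closure of $G$ for each fixed $k$;
\item[(iii)] the group of all permutations preserving a given $G$-invariant coloured graph, hypergraph or linear code.
\end{itemize}
Isomorphism of two objects as in {\rm(iii)}, each given with a primitive group of automorphisms, can also be decided in polynomial time.
\end{cor}

The primitive group is part of the input: we do not decide isomorphism of vertex-primitive graphs given on their own. The proofs use the Classification of Finite Simple Groups, and we have not tried to keep the exponents small.

Most of the work concerns affine groups. As in \cite{HLM}, we treat primitive linear groups first, separating off those with a large classical or alternating component, and then pass to wreath products. The case division follows Aschbacher's theorem \cite{Asch84}. The search for blocks and tensor decompositions goes back to \cite{HLOR,LO}, and related counts of subgroups and homomorphisms appear in \cite{Pyber,JP}. The difficulty here is that the overgroup is unknown, so we must list \emph{all} the structures that it could preserve.

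Section \ref{s:prelim} contains preliminaries. Primitive linear groups are studied in \S\ref{s:lin}. In \S\ref{s:wr} we construct test sets for transitive groups (Theorem \ref{trans}) and irreducible linear groups (Theorem \ref{irred}). Theorem \ref{main} is proved in \S\ref{s:perm}, Theorem \ref{conj} in \S\ref{s:conj}, and Corollary \ref{cor} in \S\ref{s:cor}.

\section{Preliminaries}\label{s:prelim}

All implied constants are absolute, and maps act on the right. To \emph{guess} an object means to run through a list of candidates that contains it. A run based on a wrong guess is abandoned if it fails or exceeds the stated time bound. This does no harm, since any set containing a test set is a test set. It is enough for a test set to meet $K\setminus H$ for every minimal overgroup $K$.

A linear group on $V$ is handled as a permutation group on $V$. We use the following algorithms.
\begin{itemize}
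\item[(A1)] The standard polynomial-time algorithms for permutation groups \cite{Seress,KaL}: membership, stabilizers, kernels, minimal blocks, chief series, components, and the minimal normal subgroups of a primitive group.
\item[(A2)] Given two non-abelian simple permutation groups, representatives for the isomorphisms between them modulo inner automorphisms can be found in polynomial time \cite{Kantor,LM}.
\item[(A3)] The composition factors of a module over a finite field can be found in time polynomial in the dimension and the size of the field \cite{Ronyai}.
\end{itemize}

Let $q$ be a power of a prime $p$, and let $X\le GL_m(q)$ with $O_p(X)=1$. Then $X$ acts faithfully on the direct sum of its composition factors, so it is isomorphic to a completely reducible subgroup of $GL_m(q)$. We need four bounds for such a group.
\begin{itemize}
\item[(B1)] It is generated by at most $3m/2$ elements \cite{KR}.
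\item[(B2)] It has at most $q^{O(m)}$ conjugacy classes \cite{LP}.
\item[(B3)] We have $|X/X'|\le q^m$ \cite{AG}.
\item[(B4)] If $X$ is nilpotent then $|X|\le q^{O(m)}$ \cite{Wolf}.
\end{itemize}

\begin{lem}\label{extend}
Let $X_0\trianglelefteq X_1\trianglelefteq\dots\trianglelefteq X_r=X$, with $X_0$ cyclic and each $X_{i+1}/X_i$ simple, and let $Y$ be a finite group. Suppose that for each $i$ at most $R$ homomorphisms $X_i\to Y$ are called admissible, that restrictions of admissible homomorphisms are admissible, and that admissibility can be tested in time $(|X||Y|R)^{O(1)}$. Then the admissible homomorphisms $X\to Y$ can be listed in time $(|X||Y|R)^{O(1)}$.
\end{lem}

\begin{proof}
The group $X_{i+1}$ is generated by $X_i$ and two further elements. For each admissible homomorphism on $X_i$, try all images of these two elements and keep the admissible extensions.
\end{proof}

\begin{lem}\label{count}
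Let $X$ be a quotient of a completely reducible subgroup of $GL_{2m}(q)$. Then there are at most $q^{O(m^2)}$ homomorphisms $X\to PGL_m(q)$ with completely reducible image. They can be listed in time $(|X|q^{m^2})^{O(1)}$.
\end{lem}

\begin{proof}
Let $\ell$ be a prime dividing $q-1$ and let $S$ be a Sylow $\ell$-subgroup of $X$. By (B1), $S$ is generated by $3m$ elements. Ganea's exact sequence, applied along a central series, shows that the Schur multiplier of $S$ has order at most $|S|^{3m}$. Hence $|H^2(S,\F_q^\times)|\le|S|^{3m+1}$. Also $|S|\le(\ell\,(q^2-1)_\ell)^{2m}$. Multiplying over $\ell$ gives $|H^2(X,\F_q^\times)|\le q^{O(m^2)}$.

For each cohomology class, the number of simple modules for the twisted group algebra is at most the number of conjugacy classes of $X$, which is $q^{O(m)}$ by (B2). So there are $q^{O(m^2)}$ semisimple modules of dimension $m$, and each gives at most $|PGL_m(q)|$ homomorphisms.

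By Clifford's theorem the hypothesis on $X$, and complete reducibility of a homomorphism, pass to subnormal subgroups. Complete reducibility can be tested by running through all subspaces. So Lemma \ref{extend} applies.
\end{proof}

\section{Primitive linear groups}\label{s:lin}

In this section $V$ is a vector space over $\F_p$ of order $Q$. Subalgebras of $\End(V)$ contain the identity.

Call a quasisimple group $E\le GL(V)$ \emph{large} if $V$ is the direct sum of $w$ copies of an irreducible $E$-module $U_0$, and the following holds. Over the field $F_0=\End_E(U_0)$, the module $U_0$ has dimension $u\ge30w$, and it is either the natural module for a classical group $E$ or the fully deleted permutation module for an alternating group $E$. A \emph{large component} of a linear group is a large normal subgroup. The aim of the section is to prove the following.

\begin{thm}\label{models}
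In time $Q^{O(1)}$ one can construct a family $\mathcal Y$ of subgroups of $GL(V)$, each of order $Q^{O(1)}$, with the following properties.
\begin{itemize}
\item[(i)] Every irreducible primitive subgroup of $GL(V)$ with no large component is conjugate to a subgroup of a member of $\mathcal Y$.
\item[(ii)] Given an irreducible group $H\le GL(V)$ and $Y\in\mathcal Y$, the set $\{g\in GL(V):H^g\le Y\}$ can be listed in time $Q^{O(1)}$.
\end{itemize}
\end{thm}

\subsection{Blocks and invariant subalgebras}

\begin{prop}\label{alg}
Let $H\le GL(V)$ be irreducible. In time $Q^{O(1)}$ one can list
\begin{itemize}
\item[(i)] all systems of imprimitivity for $H$;
\item[(ii)] all simple subalgebras of $\End(V)$ normalized by $H$.
\end{itemize}
\end{prop}

\begin{proof}
(i) Guess a non-zero vector $v$ in a block $V_1$, and choose a basis of $V$ from the orbit $v^H$. Each basis vector lies in a block, so $V_1$ is spanned by a subset of the basis. There are at most $Q$ subsets.

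(ii) Suppose first that we are given an abstract algebra $\cA$ of order at most $Q$, with an action of $H$ by automorphisms. We show how to list the $H$-equivariant embeddings $\cA\to\End(V)$. Such an embedding makes $V$ an irreducible module for the skew group ring of $H$ over $\cA$. Multiplication exhibits this module as a quotient of $\cA\otimes_{\F_p}V$. So we compute the composition factors $M$ of the latter by (A3), list the $H$-isomorphisms $M\to V$, and transport the action of $\cA$. For each $M$ there are at most $|\End_H(V)|\le Q$ isomorphisms.

By (B3), $H$ has at most $Q$ actions on any given finite field. We can therefore list the subfields of $\End(V)$ normalized by $H$.

Now let $\cA$ be any invariant simple subalgebra, and guess its centre $F=\F_q$. Put $n=\dim_FV$ and $H^0=C_H(F)$. Then $\cA=\End_F(W)$, where $V=W\otimes_FU$. Replacing $\cA$ by its centralizer if necessary, assume that $a=\dim W\le\sqrt n$, so that $|\cA|\le Q$. It remains to guess the action
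\[
\rho:H\to\Aut(\cA)=P\GamL_a(q).
\]
Since $H$ is irreducible on $V$, it is irreducible on $W$, and so $H^0\rho$ is completely reducible.

Let $N=\ker\rho$. As $O_p(H^0/N)=1$, the group $N$ is the intersection of the kernels of $H^0$ on the composition factors of the $FH^0$-module $\cA$. Take a minimal family of these kernels with intersection $N$, and let $r$ be its size. Omitting one member at a time gives $r$ non-trivial normal subgroups of $H^0/N$ which generate their direct product. None of them is a $p$-group. Hence $H^0/N$ has an abelian $p'$-subgroup of order at least $2^r$. Applying (B4) to its preimage in $GL_a(q)$ gives $r=O(a\log q)$.

The composition factors in question have order at most $Q$, so their kernels can be computed. They occur among the at most $n^2$ composition factors of $\End_F(V)$. The number of candidates for $N$ is therefore at most
\[
n^{O(a\log q)}=q^{O(\sqrt n\log n)}\le Q^{O(1)}.
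\]
Having guessed $N$, we list the completely reducible homomorphisms $H^0/N\to PGL_a(q)$ by Lemma \ref{count}. Finally we guess the image of an element that generates $H$ modulo $H^0$.
\end{proof}

\subsection{Large components}

\begin{lem}\label{large}
Let $E\le GL(V)$ be large, and put $\bar E=E/Z(E)$.
\begin{itemize}
\item[(i)] Given $E$ and an automorphism of $\bar E$, the elements of $GL(V)$ that normalize $E$ and induce this automorphism can be listed in time $Q^{O(1)}$.
\item[(ii)] The group $\bar E$ is not a section of $N_{GL(V)}(E)/E$.
\end{itemize}
Suppose now that we are given an irreducible group $H$ normalizing $E$, but not $E$ itself.
\begin{itemize}
\item[(iii)] In time $Q^{O(1)}$ we can list a set $\Lambda$ that contains $1$ and the full preimage in $E$ of an $\Aut(\bar E)$-invariant generating set of $\bar E$.
\item[(iv)] If $\bar E$ is a section of $\Sym(t)$, then $|E|\le Q^{O(t)}$ and $E$ can be guessed in time $Q^{O(t)}$.
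\end{itemize}
\end{lem}

\begin{proof}
The algebra spanned by $E$ is $\cA=\End_{F_0}(U_0)$. Its centralizer is $M_w(F_0)$, which has order less than $Q$. To prove (i), guess the lift of the automorphism on two generators of $E$ and solve the linear equations for an intertwining map.

The group $\bar E$ has a section $\Alt(m)$ with $m\ge u/2-2$. Choosing $\ell\in\{3,5\}\setminus\{p\}$, we get an elementary abelian $\ell$-section of rank $\lfloor m/5\rfloor>3w/2$. By (B1), $GL_w(F_0)$ has no such section. As $\Out(\bar E)$ is solvable, (ii) follows.

For the remaining parts, guess $\cA$ using Proposition \ref{alg}. Long root elements, or $3$-cycles in the alternating case, form an $\Aut(\bar E)$-invariant generating set. Their preimages are $F_0$-multiples of elements $1+x\in\cA$ with $x$ of rank at most $2$ on $U_0$. There are $Q^{O(1)}$ such multiples, which gives (iii). In (iv) we have $m\le t$, so $u=O(t)$ and $|\cA|=|U_0|^u\le Q^{O(t)}$. We guess two generators of $E$ in $\cA$.
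\end{proof}

A group has at most one large component: two distinct ones would commute, whereas each spans an algebra of order greater than $Q$.

\subsection{Proof of Theorem \ref{models}}

The members of $\mathcal Y$ are subgroups of $\GamL_n(F)$, where $F=\F_q$ and $q^n=Q$. They are of two types.

\emph{Type 1.} The stabilizer of three tensor factors $W_1,W_2,W_3$ of $V=W_1\otimes W_2\otimes W_3$, each of dimension at most $\sqrt n$.

\emph{Type 2.} Here $V=W\otimes U$ with $\dim W<\sqrt n$. The group $Y$ consists of all maps $x\otimes y$, with $x\in\GamL(W)$ and $y\in Y_U$ inducing the same automorphism of $F$. The group $Y_U\le\GamL(U)$ is one of the following:
\begin{itemize}
\item[(a)] the normalizer of an absolutely irreducible $r$-group of symplectic type, as in Aschbacher's class $\mathcal C_6$;
\item[(b)] the stabilizer of a decomposition $U=U_1\otimes\dots\otimes U_s$, where $s\ge2$, the factors have equal dimension $m\ge2$, and they may be permuted;
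\item[(c)] the normalizer of an absolutely irreducible quasisimple group $E$ with $|E|\le Q^{30}$. If $E/Z(E)=\Alt(m)$, we also require that $m^2\le c_0\log Q$, for a constant $c_0$ fixed below.
\end{itemize}

All of these groups have order $Q^{O(1)}$. Those outside (c) are written down explicitly in \cite[Chapter 4]{KL}. In (c), we construct the simple groups from their standard generators and their covers by computing second cohomology. The modules are composition factors of regular modules. The normalizers are found by listing automorphisms and solving for intertwining maps. All this takes time $Q^{O(1)}$.

\medskip\noindent\emph{Proof of (i).}
Let $K$ be irreducible and primitive, and let $F$ be a maximal subfield of $\End(V)$ normalized by $K$. Every $K$-invariant $F$-subalgebra of $\End_F(V)$ is semisimple by irreducibility and simple by primitivity, and it has centre $F$ by maximality. Passing repeatedly to centralizers, we obtain a $K$-invariant tensor decomposition of $V$ whose factors correspond to minimal invariant subalgebras.

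If every factor has dimension at most $\sqrt n$, merge factors for as long as this bound can be kept. At most three remain, so $K$ lies in a group of Type 1.

Otherwise $V=W\otimes U$, where $\dim U>\sqrt n$ and $\End_F(U)$ is a minimal invariant subalgebra. Let $K^U\le\GamL(U)$ be the group induced by $K$, taken to include the scalars $Z=F^\times$. We have $K^U\cap GL(U)\ne Z$, since otherwise $K^U$ would normalize a form of $U$ over a subfield, acting on it by scalars, and would be reducible. Let $N/Z$ be a minimal normal subgroup of $K^U/Z$ inside $PGL(U)$. Then $N$ spans $\End_F(U)$. If $N/Z$ is abelian we are in case (a), and if it has several non-abelian simple factors we are in case (b).

So let $N=ZE$ with $E$ quasisimple. Regard $E$ as acting on $V$, and define $U_0,F_0,u,w$ as above, so that $Q=|F_0|^{uw}$. By \cite[Proposition 5.5]{HLM}, which is due to Lee and Liebeck, either $U_0$ is a natural module for a classical or alternating group, or $E$ has a base of size at most $6$ on $U_0$.

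Suppose that $U_0$ is not natural. Then $|E|\le Q^6$. If $E/Z(E)=\Alt(m)$, then $m^2=O(u)$ by \cite{James} and \cite[\S5.3]{KL}. If instead $U_0$ is natural and $u<30w$, then $|F_0|^{u^2}\le Q^{30}$. In both situations we are in case (c), for a suitable $c_0$.

Finally, suppose that $E$ is large. The group $K$ normalizes $E$ and induces all its inner automorphisms. By Lemma \ref{large}(ii), $K\cap E$ is not central in $E$. Hence $E$ is a large component of $K$.

\medskip\noindent\emph{Proof of (ii).}
By Proposition \ref{alg} we can guess the field and the tensor factors that $g$ carries to the standard ones. For Type 1 this determines $g$ up to $|Y|$ choices. For Type 2 we guess the action of $g$ on $W$, at cost $q^{O(n)}$. It remains to list the $g$ with $J^g\le Y_U$, where $J=H^U$ is irreducible and contains $Z$. We may assume that $|J|\le|Y_U|$.

It is enough to guess the homomorphism $\rho:J\to Y_U$ induced by $g$, because there are at most $|U|$ intertwining maps for each $\rho$. If $J$ has $r$ generators, then we can find them and guess their images at cost $|Y_U|^{O(r)}$. This is $Q^{O(1)}$ in the following three cases, where $u=\dim U$.
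\begin{itemize}
\item Case (a), and case (c) with $E/Z(E)$ sporadic, alternating of degree at most $8$, or of Lie type in characteristic other than $p$. Here $|Y_U\cap GL(U):Z|\le2^{O(\log^2u)}$, by the Landazuri--Seitz bounds \cite[\S5.3]{KL} in the last case. So $r=O(\log^2u)$ and the cost is $q^{O(\log^4u)}$.
\item Case (b) with $s\ge3$. The linear elements of $J$ that fix every tensor factor form a normal subgroup, whose preimage in $GL_m(q)^s$ has trivial $O_p$. So $r=O(sm)$ by (B1). The cost is $q^{O(s^3m^3)}$, and $s^3m^3=O(m^s)$.
\item Case (c) with $E$ in characteristic $p$, either exceptional or classical of dimension at most $8$. Applying (B1) in the adjoint representation gives $r=O(1)$.
\end{itemize}

In the remaining cases $Y_U$ has a normal subgroup $Y^0\ge Z$ such that $Y_U/Y^0$ is abelian of rank at most $3$, and $Y^0/Z$ embeds naturally in one of
\[
PGL_m(q)\times PGL_m(q),\qquad \Sym(m),\qquad PGL_m(q_1).
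\]
These correspond to $s=2$, to $E$ alternating, and to $E$ classical with natural module $\F_{q_1}^m$. The numbers $q^{m^2}$, $2^{m^2}$ and $q_1^{m^2}$, respectively, are at most $Q^{O(1)}$.

Guess the preimage $J^0$ of $Y^0$ under $\rho$, among the kernels of the at most $|J|^3$ homomorphisms $J\to Y_U/Y^0$. It suffices to list the restrictions of $\rho$ to $J^0$, as we can then guess the images of three further generators. We apply Lemma \ref{extend} to a subnormal series of $J^0$ starting at $Z$. Let $X$ be a term of this series. An admissible homomorphism $X\to Y^0$ will map $Z$ into $Z$, and each homomorphism $X/Z\to Y^0/Z$ has at most $|\Hom(X,Z)|\le|X|$ such lifts. So we need only count modulo $Z$.

In the alternating case we impose no further condition. The graph of a homomorphism $X/Z\to\Sym(m)$ is a subgroup of $\Sym(2m)$, and there are $2^{O(m^2)}$ such subgroups \cite{Pyber}.

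If $s=2$, we admit the homomorphisms that are completely reducible on $U_1$ and $U_2$, and use Lemma \ref{count}. The required homomorphism is admissible, since the tensor product of the socles of $J^0\rho$ on $U_1$ and $U_2$ is invariant under $J\rho$.

If $E$ is classical, we admit the homomorphisms that are completely reducible on the natural module, with one addition below. Lemma \ref{count} applies because $O_p(X/Z)=1$. Suppose that $J^0\rho$ is not completely reducible, and let $S$ and $R$ be its socle and radical on the natural module. Then $S\cap R$ and $S+R$ are proper non-zero subspaces, and their stabilizer in $E$ is normalized by $J\rho$. In the presence of a form we have $R=S^\perp$, so $S\cap R$ is totally isotropic. Taking its singular part if necessary, we obtain a proper parabolic subgroup of $E$ normalized by $J\rho$, unless $p=2$, $E$ is orthogonal and $S\cap R$ is a non-singular $1$-space $\langle v\rangle$. Such a parabolic subgroup cannot exist, since the fixed space of its unipotent radical on $U$ would be a proper non-zero $J\rho$-submodule.

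In the exceptional case, the same argument shows that $J^0\rho$ is completely reducible on $v^\perp/\langle v\rangle$. We then guess $\langle v\rangle$ and use this module instead. The kernel of the projective action of the stabilizer of $\langle v\rangle$ on it has order at most $2$, so the count increases by a factor of at most $|X|$. This completes the proof. \qed

\section{Imprimitive groups}\label{s:wr}

The two main results of this section are proved together.

\begin{thm}\label{trans}
A test set in $\Sym(n)$ for a transitive group of degree $n$ can be found in time $2^{O(n)}$.
\end{thm}

\begin{thm}\label{irred}
Let $V$ be a finite vector space over $\F_p$. A test set in $GL(V)$ for an irreducible subgroup can be found in time $|V|^{O(1)}$.
\end{thm}

\subsection{Primitive permutation groups of small degree}

Let $\Delta$ be a set of size $b$ and put $Q=2^b$. A \emph{large component} of a subgroup of $\Sym(\Delta)$ means a subgroup $\Alt(\Delta)$ with $b\ge7$. Lemma \ref{large} clearly holds in this setting, with $\Sym(\Delta)$ in place of $GL(V)$, with $H$ transitive, and with $\Lambda$ consisting of $1$ and the $3$-cycles. We also need an analogue of Theorem \ref{models}.

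\begin{lem}\label{smallperm}
Given a transitive group $H\le\Sym(\Delta)$, in time $Q^{O(1)}$ we can list subgroups of $\Sym(\Delta)$ of order $Q^{O(1)}$, such that each primitive overgroup $K$ of $H$ with no large component lies in one of them.
\end{lem}

\begin{proof}
We may assume that $b$ is large. Suppose that $K$ is not $2$-transitive. A non-trivial orbital digraph of $K$ is determined by $H$ and the out-neighbourhood of one point, so we can guess it. Its automorphism group can be computed in time $2^{O(b)}$ \cite{Luks99}. This group is primitive and does not contain $\Alt(\Delta)$, so it has order at most $4^b$ \cite{PS}.

If $K$ is $2$-transitive, then it is conjugate into $AGL_d(p)$ or into the normalizer of one of the known simple $2$-transitive groups other than $\Alt(\Delta)$. This group $Y$ has order $b^{O(\log b)}$, so $H$ has $O(\log^2b)$ generators. We guess their images in $Y$ and the image of one point. These determine the conjugating permutation.
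\end{proof}

\subsection{Wreath products}

Let either $\Gamma=\Sym(\Delta)$ and $Q=2^{|\Delta|}$, or $\Gamma=GL(V_1)$ and $Q=|V_1|$. The group $\Gamma\wr\Sym(t)$ acts on $t$ blocks, each a copy of $\Delta$ or $V_1$. For a subgroup $K$, write $\bar K$ for its image in $\Sym(t)$, and $K_1$ for the group induced on the first block by its stabilizer.

Let $H$ be a transitive, respectively irreducible, subgroup. Choose $h_i\in H$ carrying the first block to the $i$th, with $h_1=1$, and use these elements to identify the blocks. If $x=(y_1,\dots,y_t)\sigma$, then
\begin{equation}\label{coord}
y_i\text{ is the map induced on the first block by }h_i\,x\,h_{i\sigma}^{-1}.
\end{equation}
In particular, every $K\ge H$ lies in $K_1\wr\Sym(t)$.

\begin{prop}\label{wreath}
Given $H$ and a test set $\bar L$ for $\bar H$ in $\Sym(t)$, in time $Q^{O(t)}(|\bar L|+1)$ we can list a set that meets $K\setminus H$ for every minimal overgroup $K$ of $H$ in $\Gamma\wr\Sym(t)$ with $K_1$ primitive.
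\end{prop}

\begin{proof}
Let $B=K\cap\Gamma^t$, and let $B_1\trianglelefteq K_1$ be its projection to the first coordinate. If $\bar K=\bar H$ then $B\not\le H$, and we put $\sigma=1$. Otherwise we guess $\sigma\in\bar L\cap(\bar K\setminus\bar H)$. In either case $\bar K=\langle\bar H,\sigma\rangle$ by minimality, and there is an element
\[
x=(y_1,\dots,y_t)\sigma\in K\setminus H.
\]

If $K_1$ has no large component, guess a group of order $Q^{O(1)}$ containing it, using Theorem \ref{models} or Lemma \ref{smallperm} for $H_1$. Then guess each $y_i$ in this group.

Now let $E$ be a large component of $K_1$. By Lemma \ref{large}(i), it suffices to guess $E$ and the automorphisms $\alpha_i$ of $\bar E=E/Z(E)$ induced by the $y_i$. Either $B_1$ centralizes $E$, or $E\le B_1$.

\medskip\noindent\emph{The case when $B_1$ centralizes $E$.}
Let $X$ be the stabilizer of $1$ in $\bar K$. The action of $K_1$ on $\bar E$ gives a homomorphism $\theta:X\to\Aut(\bar E)$ whose image contains the inner automorphisms. So $\bar E$ is a section of $\Sym(t)$, and we guess $E$ by Lemma \ref{large}(iv).

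By the Jordan--H\"older theorem, $\theta$ is the action of $X$ on a factor of any given chief series, transported by an isomorphism from that factor to $\bar E$. There are at most $|E|^2\le Q^{O(t)}$ such isomorphisms for each factor, so we can guess $\theta$. By \eqref{coord}, $\alpha_i$ is the image under $\theta$ of $\bar h_i\sigma\bar h_{i\sigma}^{-1}$.

\medskip\noindent\emph{The case when $E\le B_1$.}
The group $B/(B\cap E^t)$ embeds in $(N_\Gamma(E)/E)^t$, so it has no section $\bar E$, by Lemma \ref{large}(ii). It follows that $B\cap E^t$ has non-central projections to the coordinates. These are normal in $K_1$, so they equal $E$.

Let $D$ be the last term of the derived series of $B\cap E^t$. By Scott's lemma on subdirect products, there is a partition of $\{1,\dots,t\}$ such that $D$ is a central product of quasisimple groups $D_I$, one for each part $I$. The group $D_I$ is supported on $I$, and modulo centres it is a diagonal subgroup of $\bar E^I$.

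Let $\Lambda$ be as in Lemma \ref{large}(iii). Each $D_I$ is generated by elements of $\Lambda^t$. So if $D\not\le H$, then $\Lambda^t$ meets $K\setminus H$.

Suppose finally that $D\le H$. Then $D$ is the normal closure of a component of $H$, so we can guess $D$, and with it $E$. For $i,j$ in the same part, let $\lambda_{ij}\in\Aut(\bar E)$ be the map linking coordinate $i$ to coordinate $j$. Since $x$ normalizes $D$,
\begin{equation}\label{link}
\alpha_j=\lambda_{ij}^{-1}\,\alpha_i\,\lambda_{i\sigma,j\sigma}.
\end{equation}
Choose one index $i$ in each part. Multiplying $x$ by an element of $D$, we may alter these $\alpha_i$ independently by inner automorphisms. By (A2) we can guess them at cost $|\Out(\bar E)|^t\le Q^t$. Equation \eqref{link} gives the others.
\end{proof}

\subsection{Proof of Theorems \ref{trans} and \ref{irred}}

Let $H\le\Sym(n)$ be transitive with $n>1$, and let $K$ be a minimal overgroup. Guess a block $\Delta$ for $K$ that is minimal subject to $|\Delta|>1$; there are at most $2^n$ choices. The images of $\Delta$ under $H$ form a block system for $K$ with $t\le n/2$ blocks, and $K_1$ is primitive. Compute $\bar L$ by induction and apply Proposition \ref{wreath}, with $Q^t=2^n$. The running time satisfies
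\[
f(n)\le2^{O(n)}\bigl(f(\lfloor n/2\rfloor)+1\bigr),
\]
and so $f(n)=2^{O(n)}$. This proves Theorem \ref{trans}.

Now let $H\le GL(V)$ be irreducible and let $K$ be a minimal overgroup. Choose a $K$-invariant decomposition $V=V_1\oplus\dots\oplus V_t$ with $t\ge1$ maximal, so that $K_1$ is primitive. We can guess it by Proposition \ref{alg}(i). The group $\bar H$ is transitive and $H_1$ is irreducible. Theorem \ref{trans} provides $\bar L$ in time $2^{O(t)}\le|V|^{O(1)}$. Proposition \ref{wreath}, with $Q^t=|V|$, now gives Theorem \ref{irred}. \qed

\section{Primitive permutation groups}\label{s:perm}

In this section we prove Theorem \ref{main}. Let $G\le\Sym(\Omega)$ be primitive of degree $n$, let $M=\Soc(G)$, and let $K$ be a minimal overgroup. We must guess an element of $K\setminus G$ in time $n^{O(1)}$, and we may assume that $n$ is large. We use the O'Nan--Scott theorem freely, together with the fact that a non-abelian simple group $T$ with a faithful action of degree $m$ satisfies $|\Out(T)|<m$ \cite[Lemma 2.7]{AG}.

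\subsection{Overgroups normalizing the socle}\label{ss:same}

Suppose that $K$ normalizes $M$. If $M$ is abelian, then $G$ and $K$ are affine groups on the same space, and Theorem \ref{irred} applies to their point stabilizers. For non-abelian socles we use the following lemma.

\begin{lem}\label{socle}
Let $M,M'\le\Sym(\Omega)$ be non-abelian socles of primitive groups, and fix a bijection between their simple factors. In polynomial time we can list representatives, modulo $M'$, of the permutations that conjugate $M$ to $M'$ and induce this bijection.
\end{lem}

\begin{proof}
Let $M\cong T^k$. By the O'Nan--Scott theorem, $|\Out(T)|^k\le n^2$. Using (A2), list the isomorphisms $M\to M'$ that induce the bijection, modulo inner automorphisms. As $M$ is transitive, a permutation inducing a given isomorphism is determined by the image of one point.
\end{proof}

If $M$ is a minimal normal subgroup of $G$, let $\Sigma$ be the set of its simple factors. Otherwise $M$ is the product of two regular normal subgroups. A point stabilizer in $M$ then pairs the simple factors of one with those of the other, and we let $\Sigma$ be the set of pairs. In both cases the normalizer of $M$ acts on $\Sigma$, the group $G$ is transitive on $\Sigma$, and $|\Sigma|\le\log n$.

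As in the proof of Proposition \ref{wreath}, some $x\in K\setminus G$ induces on $\Sigma$ either the identity or an element of a test set for $G^\Sigma$. By Theorem \ref{trans} we can guess this permutation. There are then at most $2^{|\Sigma|}$ possibilities for the action of $x$ on the simple factors. Lemma \ref{socle} gives $x$ modulo $M$, which is enough since $M\le G$.

\subsection{Almost simple overgroups}

From now on $K$ does not normalize $M$. Then $N=\Soc(K)$ is not contained in $G$, since otherwise $N=M$. Hence $K=GN$. We need the following consequence of Praeger's solution of the inclusion problem.

\begin{thm}[\cite{Praeger}]\label{incl}
Let $G<K$ be primitive groups with $K=G\Soc(K)$, and suppose that $K$ does not normalize $\Soc(G)$. Then one of the following holds:
\begin{itemize}
\item[(i)] $K$ is almost simple;
\item[(ii)] $\Omega=\Delta^k$ with $k\ge2$, and $T^k\le K\le K_1\wr\Sym(k)$, where $K_1\le\Sym(\Delta)$ is primitive and almost simple with socle $T$;
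\item[(iii)] $\Omega=\Delta^k$ with $|\Delta|=8$, $\Soc(G)=PSL_2(7)^k$, and $K\le AGL_3(2)\wr\Sym(k)$ has socle $(C_2^3)^k$.
\end{itemize}
\end{thm}

Case (i) is settled by the next result, since some generator of $N$ lies outside $G$.

\begin{prop}\label{as}
Given a primitive group $G$ of degree $n$, in polynomial time we can list subgroups of $\Sym(n)$ that include the socle $T$ of every almost simple minimal overgroup $K$ with $T\not\le G$.
\end{prop}

\begin{proof}
We put $\Alt(n)$ on the list, and assume that $T\ne\Alt(n)$.

Suppose first that $|K|\le n^C$, for a sufficiently large constant $C$. Maximal subgroups of almost simple groups are generated by $6$ elements \cite{BLS}. This applies both to $G$ and to a point stabilizer $K_\alpha$. So we can guess an abstract copy of $K$ and of $K_\alpha$, and hence a permutation group conjugate to $K$. We then guess the images in it of six generators of $G$, and the image of one point. These determine the conjugating permutation.

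Now let $|K|>n^C$. Non-standard actions of almost simple groups have bounded base size \cite{LS}. Therefore $T$ is either an alternating group of large degree acting on subsets or partitions, or a classical group of large dimension in a subspace action. We guess this action and construct it. Since $K=GK_\alpha$ is a factorization into maximal subgroups not containing $T$, the classification in \cite{LPS90} applies. We use it as follows.

If $T=\Alt(m)$ acts on partitions, then $M=\Alt(m-1)$. If it acts on $j$-subsets with $j\ge2$, then $G$ is $j$-homogeneous on $m$ points. Its socle is transitive on the $j$-subsets, so $M$ is one of the known simple $2$-transitive groups.

If $T$ is classical of large dimension, then $G\cap T$ is one of the geometric subgroups in \cite[Table 1]{LPS90}, and it has at most two non-abelian composition factors. These subgroups are described explicitly in \cite[Chapter 4]{KL}, and they form polynomially many conjugacy classes in $T$. If $M$ is non-abelian, it is a product of at most two components of such a subgroup. If $M$ is abelian, then $n$ is a prime power. In that case $T$ is a linear group acting on points or hyperplanes \cite{Gur}, and $M$ lies in a Singer cycle, so it has prime order $n$.

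Thus in all cases we can guess, inside our copy of $T$, the subgroup $J$ that corresponds to $M$. We list the permutations conjugating $J$ to $M$, modulo $M$. This is immediate if $M$ has prime order, and otherwise it follows from Lemma \ref{socle}. Since $M\le T$, one of the listed permutations carries our copy to $T$.
\end{proof}

\subsection{Overgroups in product action}

Consider case (ii) of Theorem \ref{incl}, so that $N=T^k$. As $K=GN$, the group $G$ is transitive on the coordinates. Let $G_1$ be the primitive group that it induces on $\Delta$. We identify the coordinates using elements of $G$, so that $G\le G_1\wr\Sym(k)$ and $K_1=G_1T$.

Fix $\alpha\in\Omega$, and let $\Pi$ be the set of points with the same first coordinate as $\alpha$. The images of $\Pi$ under $G$ determine the product structure. So it suffices to guess $\Pi$ and $T$. Indeed, some generator of $T$, acting on the first coordinate alone, lies outside $G$, since otherwise $N\le G$.

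Put $J=G\cap N$. We claim that $J\ne1$. Choose a prime $r$ dividing $|\Delta|$ to a higher power than it divides $|\Out(T)|$. If $J=1$, then $|\Delta|^k$ divides $|G|$, which divides $|\Out(T)|^kk!$. So $r^k$ divides $k!$, a contradiction. Hence $J$ is transitive. Let $R$ be its projection to the first coordinate.

\medskip\noindent\emph{The case $R=T$.}
Here $T=\Soc(G_1)$, so we need only guess $\Pi$. By Scott's lemma $J$ is a product of diagonal copies of $T$, and it is a minimal normal subgroup of $G$. Let $S$ be the factor that acts on the first coordinate, and let $J^*$ be the product of the others. The stabilizer of $\Pi$ in $J$ is $S_\Pi\times J^*$.

The group $S_\Pi$ is isomorphic to the intersection of $T$ with a maximal subgroup of $K_1$, so it is generated by $4$ elements \cite{BLS}. Therefore $\Pi$ is the smallest block for $J$ containing $\alpha^{J^*}$ and four further points. We guess $J$, $S$ and these points.

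\medskip\noindent\emph{The case $R<T$.}
The group $G$ normalizes $R^k$, so $J=R^k$ by the maximality of $G$ in $K$. Since $1<R<T$ and $G_1$ normalizes $R$, we have $T\not\le G_1$.

If $G_1\le X<K_1$, then $G$ normalizes $(X\cap T)^k$, a proper subgroup of $N$ containing $J$. Hence $X\cap T=R$, and $X=G_1(X\cap T)=G_1$. Thus $K_1$ is a minimal overgroup of $G_1$. Once $\Pi$ is known, we can guess $T$ by applying Proposition \ref{as} to $G_1$.

To guess $\Pi$, take a minimal normal subgroup $A$ of $G$ inside $R^k$. If $A$ is non-abelian, each of its simple factors acts on a single coordinate. Then $\Pi$ is the orbit of $\alpha$ under a product of some of these factors, and there are at most $n$ such products. If $A$ is abelian, it is regular, so it equals the product of its projections. These form a system of imprimitivity for $G_\alpha$ on $A$, which we guess by Proposition \ref{alg}(i).

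\medskip
Finally, in case (iii) of Theorem \ref{incl} we guess $\Pi$ from the simple factors of $M$ as above, and list all $8!$ permutations of the first coordinate.

We have now constructed a test set $L$. The minimal overgroups of $G$ are the minimal members of $\{\langle G,x\rangle:x\in L\setminus G\}$. This completes the proof of Theorem \ref{main}. \qed

\section{Conjugacy}\label{s:conj}

In this section we prove Theorem \ref{conj}. Suppose that $G^x=G'$, where $G$ and $G'$ are primitive. We guess $x$ modulo $G'$; each guess is easily checked.

For two transitive groups of degree $t$, representatives of all conjugating permutations, modulo the second group, can be listed in time $2^{O(t)}$. Indeed, one conjugating element and the normalizer can be computed in this time \cite{Wie}, and a transitive group has index $2^{O(t)}$ in its normalizer \cite{GMP}.

If the socles are non-abelian, we apply this to the actions on the sets $\Sigma$ of \S\ref{ss:same}, and finish by Lemma \ref{socle}.

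In the affine case we may take $x$ to be linear, conjugating the irreducible point stabilizer $H$ to $H'$. Choose a decomposition $V=V_1\oplus\dots\oplus V_t$ for $H$ with $H_1$ primitive, and put $Q=|V_1|$. Guess its image under $x$, by Proposition \ref{alg}(i). Multiplying $x$ by an element of $H'$, we may also guess the induced bijection $\sigma$ of blocks, and we number the blocks so that $1\sigma=1$. Choose transversals $h_i\in H$ and $h_i'\in H'$ as in \S\ref{s:wr}. The $i$th coordinate of $x$ is induced by
\begin{equation}\label{coord2}
h_i\,x\,(h'_{i\sigma})^{-1}=x\,z_i,\qquad\text{where }z_i=h_i^{\,x}(h'_{i\sigma})^{-1}\in H'.
\end{equation}
The element $z_i$ stabilizes the first block, and its action on the set of blocks is known.

Suppose that $H_1$ has no large component. By Theorem \ref{models} we can find $Y\in\mathcal Y$ and $g$ with $H_1^g\le Y$, and list all $g'$ with $(H_1')^{g'}\le Y$. The restriction of $x$ to $V_1$ is one of the maps $g(g')^{-1}$. Since $|H_1'|\le Q^{O(1)}$, we can then guess all the coordinates using \eqref{coord2}.

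Suppose that $H_1$ has a large component $E$, and let $E'$ be that of $H_1'$. As in Lemma \ref{large}(i), it suffices to guess the isomorphisms $\bar E\to\bar E'$ induced by the coordinates of $x$. If the kernel of $H$ on the set of blocks centralizes $E$, then $|E|\le Q^{O(t)}$ and we guess the first isomorphism directly. The others follow from \eqref{coord2}, because the action of $z_i$ on $\bar E'$ depends only on its action on the blocks.

Otherwise $x$ carries the subgroup $D$ of $H$, defined as in the proof of Proposition \ref{wreath}, to the corresponding subgroup $D'$ of $H'$. Working modulo $D'$, we guess one isomorphism for each part by (A2), and obtain the others as in \eqref{link}.

In each case the cost is $Q^{O(t)}=|V|^{O(1)}$. \qed

\section{Proof of Corollary \ref{cor}}\label{s:cor}

Let $K$ be an overgroup of $G$ with a membership test, and compute a test set $L$ for $G$. If no element of $L\setminus G$ lies in $K$, then $K=G$. Otherwise adjoin such an element to $G$ and repeat. The group remains primitive and its order at least doubles, so there are at most $n\log n$ rounds. This proves (i). Membership in each of the groups in (ii) and (iii) can be tested in polynomial time, so these parts follow.

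For the last assertion, compute the full automorphism groups $A$ and $A'$ of the two objects. Any isomorphism conjugates $A$ to $A'$. By Theorem \ref{conj} we can decide whether the groups are conjugate, and find $x$ with $A^x=A'$ if they are. Every isomorphism then lies in $N_{\Sym(n)}(A)x$. Apart from finitely many degrees, a primitive group has index less than $n$ in its normalizer \cite{GMP}. So we compute the normalizer by (ii), and test $yx$ for one element $y$ from each coset of $A$. \qed

\begin{thebibliography}{99}
\bibitem{Asch84} M. Aschbacher, On the maximal subgroups of the finite classical groups, \emph{Invent. Math.} \textbf{76} (1984).
\bibitem{Asch09} M. Aschbacher, Overgroups of primitive groups, \emph{J. Aust. Math. Soc.} \textbf{87} (2009).
\bibitem{AG} M. Aschbacher and R. M. Guralnick, On abelian quotients of primitive groups, \emph{Proc. Amer. Math. Soc.} \textbf{107} (1989).
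\bibitem{Babai} L. Babai, Graph isomorphism in quasipolynomial time, \emph{Proc. STOC} (2016).
\bibitem{BLS} T. C. Burness, M. W. Liebeck and A. Shalev, Generation and random generation: from simple groups to maximal subgroups, \emph{Adv. Math.} \textbf{248} (2013).
\bibitem{CRD} M. S. Chang and C. M. Roney-Dougal, Primitive normalisers in quasipolynomial time, \emph{Arch. Math.} \textbf{118} (2022).
\bibitem{EP} S. Evdokimov and I. Ponomarenko, Two-closure of odd permutation group in polynomial time, \emph{Discrete Math.} \textbf{235} (2001).
\bibitem{Gur} R. M. Guralnick, Subgroups of prime power index in a simple group, \emph{J. Algebra} \textbf{81} (1983).
\bibitem{GMP} R. M. Guralnick, A. Mar\'oti and L. Pyber, Normalizers of primitive permutation groups, \emph{Adv. Math.} \textbf{310} (2017).
\bibitem{HJ} M. Hajiaghayi and M. JafariRaviz, Deterministic $n^{O(\log n)}$ graph isomorphism algorithm via inherited decompositions, arXiv:2611.01399.
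\bibitem{HLM} Z. Halasi, M. W. Liebeck and A. Mar\'oti, Base sizes of primitive groups: bounds with explicit constants, \emph{J. Algebra} \textbf{521} (2019).
\bibitem{HLOR} D. F. Holt, C. R. Leedham-Green, E. A. O'Brien and S. Rees, Testing matrix groups for primitivity, \emph{J. Algebra} \textbf{184} (1996).
\bibitem{JP} A. Jaikin-Zapirain and L. Pyber, Random generation of finite and profinite groups and group enumeration, \emph{Ann. of Math.} \textbf{173} (2011).
\bibitem{James} G. D. James, On the minimal dimensions of irreducible representations of symmetric groups, \emph{Math. Proc. Cambridge Philos. Soc.} \textbf{94} (1983).
\bibitem{Kantor} W. M. Kantor, Sylow's theorem in polynomial time, \emph{J. Comput. System Sci.} \textbf{30} (1985).
\bibitem{KaL} W. M. Kantor and E. M. Luks, Computing in quotient groups, \emph{Proc. STOC} (1990).
\bibitem{KL} P. Kleidman and M. W. Liebeck, \emph{The subgroup structure of the finite classical groups}, Cambridge Univ. Press, 1990.
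\bibitem{KR} L. G. Kov\'acs and G. R. Robinson, Generating finite completely reducible linear groups, \emph{Proc. Amer. Math. Soc.} \textbf{112} (1991).
\bibitem{LO} C. R. Leedham-Green and E. A. O'Brien, Recognising tensor products of matrix groups, \emph{Internat. J. Algebra Comput.} \textbf{7} (1997).
\bibitem{LPS87} M. W. Liebeck, C. E. Praeger and J. Saxl, A classification of the maximal subgroups of the finite alternating and symmetric groups, \emph{J. Algebra} \textbf{111} (1987).
\bibitem{LPS90} M. W. Liebeck, C. E. Praeger and J. Saxl, The maximal factorizations of the finite simple groups and their automorphism groups, \emph{Mem. Amer. Math. Soc.} \textbf{86} (1990), no. 432.
\bibitem{LP} M. W. Liebeck and L. Pyber, Upper bounds for the number of conjugacy classes of a finite group, \emph{J. Algebra} \textbf{198} (1997).
\bibitem{LS} M. W. Liebeck and A. Shalev, Simple groups, permutation groups, and probability, \emph{J. Amer. Math. Soc.} \textbf{12} (1999).
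\bibitem{Luks93} E. M. Luks, Permutation groups and polynomial-time computation, in \emph{Groups and computation}, DIMACS Ser. \textbf{11}, 1993.
\bibitem{Luks99} E. M. Luks, Hypergraph isomorphism and structural equivalence of Boolean functions, \emph{Proc. STOC} (1999).
\bibitem{LM} E. M. Luks and T. Miyazaki, Polynomial-time normalizers, \emph{Discrete Math. Theor. Comput. Sci.} \textbf{13} (2011).
\bibitem{PV} I. Ponomarenko and A. Vasil'ev, Two-closures of supersolvable permutation groups in polynomial time, \emph{Comput. Complexity} \textbf{29} (2020).
\bibitem{Praeger} C. E. Praeger, The inclusion problem for finite primitive permutation groups, \emph{Proc. London Math. Soc.} \textbf{60} (1990).
\bibitem{PS} C. E. Praeger and J. Saxl, On the orders of primitive permutation groups, \emph{Bull. London Math. Soc.} \textbf{12} (1980).
\bibitem{Pyber} L. Pyber, Enumerating finite groups of given order, \emph{Ann. of Math.} \textbf{137} (1993).
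\bibitem{RDS} C. M. Roney-Dougal and S. Siccha, Normalisers of primitive permutation groups in quasipolynomial time, \emph{Bull. London Math. Soc.} \textbf{52} (2020).
\bibitem{Ronyai} L. R\'onyai, Computing the structure of finite algebras, \emph{J. Symbolic Comput.} \textbf{9} (1990).
\bibitem{Seress} \'A. Seress, \emph{Permutation group algorithms}, Cambridge Univ. Press, 2003.
\bibitem{Siccha} S. Siccha, Towards efficient normalizers of primitive groups, \emph{Proc. ICMS} (2020).
\bibitem{Skr} S. V. Skresanov, Two-closure of rank $3$ groups in polynomial time, \emph{J. Algebra} \textbf{633} (2023).
\bibitem{Wie} D. Wiebking, Normalizers and permutational isomorphisms in simply-exponential time, \emph{Proc. SODA} (2020).
\bibitem{Wolf} T. R. Wolf, Solvable and nilpotent subgroups of $GL(n,q^m)$, \emph{Canad. J. Math.} \textbf{34} (1982).
\end{thebibliography}

\end{document}
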